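\documentclass{amsart}

\usepackage{amssymb}
\usepackage{mathptmx}
\usepackage{thmtools,thm-restate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Bdd}{\mathbb{B}}
\newcommand{\Cpt}{\mathbb{K}}
\newcommand{\UCP}{\operatorname{UCP}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\id}{\mathrm{id}}

\title[Extensibility of lifts]{Extensibility of completely positive lifts and uncountable free groups}
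\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A unital $C^*$-algebra has the lifting property (LP) if every unital completely positive map from it into a quotient $C^*$-algebra has a unital completely positive lift. Kirchberg proved that the full $C^*$-algebra of a countable free group has the LP, and the uncountable case has remained open. We show that $C^*(\F_\kappa)$ has the LP if and only if $\kappa\leq\aleph_1$. This gives the first uncountable group with the LP and answers a question of Fournier-Facio and Willett. Both directions hold more generally: the LP passes to full free products of $\aleph_1$ many separable $C^*$-algebras, and no $C^*$-algebra of density character greater than $\aleph_1$ has the LP. We also prove that the LP of a group passes to all of its twisted group $C^*$-algebras, and that it is a measure equivalence invariant of countable groups.
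\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Whether a completely positive map into a quotient $B/J$ can be lifted to $B$ is a basic question in the theory of extensions of $C^*$-algebras \cite{arveson1977,choieffros,effroshaagerup}. Following Kirchberg \cite{kirchberg1993}, a unital $C^*$-algebra $A$ has the \emph{lifting property (LP)} if every unital completely positive (u.c.p.) map $A\to B/J$ has a u.c.p. lift. It has the \emph{local lifting property (LLP)} if such lifts exist on each finite-dimensional operator system in $A$. A discrete group is said to have either property when its full $C^*$-algebra does.

The two classical sources of the LP are separable nuclear $C^*$-algebras \cite{choieffros} and countable free groups \cite{kirchberg1994}. Much more is now known for countable groups. Fournier-Facio and Willett \cite{ffw} established the LP for $3$-manifold groups and limit groups, among others. On the negative side, the LLP fails for $\SL_3(\Z)$ \cite{isw} and, by recent work of Ioana \cite{ioana} and Roydor \cite{roydor}, for $\F_2\times\F_2$.

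The known positive results on the LP depend on separability, since the lift is obtained as the limit of a sequence of approximate lifts. For instance, Kirchberg's theorem gives the LLP for the free group $\F_\kappa$ of any rank $\kappa$, but gives the LP only for countable $\kappa$. Fournier-Facio and Willett ask whether some uncountable group has the LP and, in particular, whether a free or a free abelian group of uncountable rank does \cite[Question~1.13]{ffw}. Gould \cite{gould} settled the abelian case by showing that the LP fails for every group with an uncountable abelian subgroup.

Here we settle the rest of the question. Our strategy has a parallel in the work of Brice\~no, Bustos-Gajardo and Donoso-Echenique \cite{bbd} on invertible extensions of invariant measures. To extend a measure to a free group, they extend Markov chains along the Cayley tree and then pass to a weak-* limit. To rule out an extension, they prescribe transitions that are admissible on each edge but contradict one another around a cycle. We use none of their statements, but both mechanisms have analogues for u.c.p. maps. The analogue of the first gives a relative form of the known fact that the LP is preserved by free products of two separable algebras (see \cite{boca1997,endersshulman}).

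\begin{restatable}{prop}{relativelifting}\label{prop:A}
Let $A_1$ and $A_2$ be separable unital $C^*$-algebras with the LP, and let $\varphi\colon A_1\ast A_2\to B/J$ be a u.c.p. map. Then every u.c.p. lift of $\varphi|_{A_1}$ extends to a u.c.p. lift of $\varphi$.
\end{restatable}

Since the given lift is kept exactly, Proposition~\ref{prop:A} can be iterated through all countable ordinals. Our first theorem shows that no method can go further. Its proof uses a contradiction around a triangle.

\begin{restatable}{thm}{densitybound}\label{thm:B}
Every unital $C^*$-algebra with the LP has density character at most $\aleph_1$.
\end{restatable}

The two results together determine which free products of separable algebras have the LP. We know of no earlier example of a non-separable $C^*$-algebra with this property.

\begin{restatable}{thm}{freeproducts}\label{thm:C}
Let $(A_i)_{i\in I}$ be separable unital $C^*$-algebras of dimension at least two. The following are equivalent:
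\begin{enumerate}
\item[(i)] The unital full free product $\ast_{i\in I}A_i$ has the LP.
\item[(ii)] Every $A_i$ has the LP and $|I|\leq\aleph_1$.
\end{enumerate}
In particular, the free group $\F_\kappa$ has the LP if and only if $\kappa\leq\aleph_1$.
\end{restatable}

The threshold $\aleph_1$ has a commutative precedent. Ditor and Haydon \cite{ditorhaydon} proved that the space of probability measures on a compact space $K$ is an absolute retract if and only if $K$ is a Dugundji space of weight at most $\aleph_1$; see also \cite{shchepin}. Their result implies Theorem~\ref{thm:B} for commutative algebras, and our proof extends their bound on the weight to all state spaces.

Finally, we establish two permanence properties for groups. The first answers \cite[Question~1.12]{ffw} for the LP. That question is also posed for the LLP, and we do not settle that version.

\begin{restatable}{thm}{permanence}\label{thm:D}
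Let $\Gamma$ be a group with the LP.
\begin{enumerate}
\item For every normalized $2$-cocycle $\sigma\colon\Gamma\times\Gamma\to\T$, the twisted full $C^*$-algebra $C^*(\Gamma,\sigma)$ has the LP.
\item If $\Gamma$ is countable, then every measure subgroup of $\Gamma$ has the LP. In particular, the LP is a measure equivalence invariant of countable groups.
\end{enumerate}
\end{restatable}

It follows, for example, that $\SL_2(\Z[1/p])$, $\SL_2(\Z[\sqrt2])$ and the simple groups of Burger and Mozes do not have the LP.

Notation and the results we quote are collected in \S\ref{sec1}. In \S\ref{sec2}, we approximate extensions of a u.c.p. map by Markov products and deduce Proposition~\ref{prop:A}. Theorem~\ref{thm:B} is proved in \S\ref{sec3}. In \S\ref{sec4}, we prove Theorems~\ref{thm:C} and~\ref{thm:D} and give examples.

\section{Preliminaries}\label{sec1}

\subsection{The lifting property}

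We write $\UCP(A,B)$ for the convex set of u.c.p. maps between unital $C^*$-algebras. Ideals are closed and two-sided, and $q\colon B\to B/J$ denotes the quotient map. The \textbf{density character} of a Banach space is the least cardinality of a dense subset. We refer to \cite{brownozawa} for background.

\begin{definition}
A unital $C^*$-algebra $A$ has the \textbf{lifting property} if, for every unital $C^*$-algebra $B$, every ideal $J$ of $B$ and every $\varphi\in\UCP(A,B/J)$, there exists $\psi\in\UCP(A,B)$ with $q\circ\psi=\varphi$.
\end{definition}

No separability is assumed here. We call $A$ a \textbf{retract} of $A'$ if $\id_A$ factors as a composition of u.c.p. maps $A\to A'\to A$. The LP clearly passes to retracts.

For a group $\Gamma$, the elements of $\UCP(C^*(\Gamma),B)$ correspond to the functions $\psi\colon\Gamma\to B$ with $\psi(e)=1$ that are \textbf{positive definite}, meaning that $[\psi(g^{-1}h)]_{g,h\in F}\geq0$ for every finite $F\subseteq\Gamma$.

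The following consequence of the LP is known (see \cite{pisier}), and we recall its proof.

\begin{lemma}\label{lem:kaplansky}
Suppose that $A$ has the LP, and let $C\subseteq\Bdd(K)$ be a $C^*$-algebra containing the identity operator. Then every $u\in\UCP(A,C'')$ is the pointwise strong limit of a net in $\UCP(A,C)$.
\end{lemma}

\begin{proof}
Consider the bounded nets in $C$ that are indexed by the strong-* neighborhoods of $0$ and converge in the strong-* topology. They form a unital $C^*$-algebra $N$. Taking the limit is a $*$-homomorphism $N\to C''$, which is onto by Kaplansky's density theorem. The coordinates of a u.c.p. lift of $u$ to $N$ form the required net.
\end{proof}

We will use Stinespring's theorem in the following form.

\begin{lemma}\label{lem:stinespring}
Let $M\subseteq\Bdd(H)$ be a von Neumann algebra and $\Theta\in\UCP(A,M)$. There exist an isometry $V\colon H\to K$, a unital representation $\pi$ of $A$ on $K$, and a normal unital representation $\rho$ of $M'$ on $K$ commuting with $\pi$, such that
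\[
\Theta(a)=V^*\pi(a)V\quad\text{and}\quad\rho(y)V=Vy\qquad\text{for all }a\in A,\ y\in M'.
\]
\end{lemma}

Here $(K,\pi,V)$ is the minimal Stinespring dilation, and $\rho$ is provided by \cite[Theorem~1.3.1]{arveson1969}. Recall also that every normal unital representation of $M'$ is equivalent to a subrepresentation of $y\mapsto y\otimes1$ on $H\otimes\ell^2(T)$ for some set $T$ \cite[Theorem~IV.5.5]{takesaki}.

\subsection{Free products and Markov products}

All free products are full and amalgamated over the scalars, so that $C^*(\ast_i\Gamma_i)=\ast_iC^*(\Gamma_i)$. The free product of a subfamily is identified with a subalgebra of the whole free product.

\begin{theorem}[Boca \cite{boca1991}]\label{thm:boca}
For $i=1,2$, let $\omega_i$ be a state on $A_i$ and let $u_i\in\UCP(A_i,C)$. There is a unique $u_1\ast u_2\in\UCP(A_1\ast A_2,C)$ such that
\begin{equation}\label{eq:markov}
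(u_1\ast u_2)(a_1\cdots a_n)=u_{i_1}(a_1)\cdots u_{i_n}(a_n)
\end{equation}
whenever $a_k\in\ker\omega_{i_k}$ and $i_k\neq i_{k+1}$ for all $k$. It extends both $u_1$ and $u_2$.
\end{theorem}

The states will be fixed arbitrarily and omitted from the notation. We call $u_1\ast u_2$ the \textbf{Markov product} of $u_1$ and $u_2$: for a free product of groups with their canonical traces, \eqref{eq:markov} multiplies transition operators along a path in a tree.

\begin{lemma}\label{lem:continuity}
Let $\pi$ be a unital representation of $A_1\ast A_2$ on $K$. If the nets $u_i^\nu\in\UCP(A_i,\Bdd(K))$ converge pointwise strongly to $\pi|_{A_i}$ for $i=1,2$, then $u_1^\nu\ast u_2^\nu$ converges pointwise strongly to $\pi$.
\end{lemma}

\begin{proof}
Multiplication is strongly continuous on bounded sets, so we have convergence on the words in \eqref{eq:markov}. Together with $1$, these words span a dense subspace, and all the maps involved are contractive.
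\end{proof}

\subsection{Two combinatorial facts}

The \textbf{$\Delta$-system lemma} states that, for every family $(F_\alpha)_{\alpha<\omega_2}$ of finite sets, there are a set $I\subseteq\omega_2$ of cardinality $\aleph_2$ and a set $R$ such that $F_\alpha\cap F_\beta=R$ for all distinct $\alpha,\beta\in I$.

The second fact is a case of Kuratowski's free set theorem \cite{kuratowski}. Its use as an obstruction to lifting problems of size $\aleph_2$ goes back, in an algebraic setting, to Wehrung \cite{wehrung}. We write $[I]^2$ for the set of two-element subsets of $I$.

\begin{lemma}\label{lem:kuratowski}
Let $|I|=\aleph_2$, and let $\Phi(p)$ be a finite subset of $I$ for each $p\in[I]^2$. There are distinct $\alpha,\beta,\gamma\in I$ such that
\[
\alpha\notin\Phi(\{\beta,\gamma\}),\qquad\beta\notin\Phi(\{\alpha,\gamma\}),\qquad\gamma\notin\Phi(\{\alpha,\beta\}).
\]
\end{lemma}

\begin{proof}
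Fix $I_0\subseteq I_1\subseteq I$ with $|I_0|=\aleph_0$ and $|I_1|=\aleph_1$. Choose $\gamma\in I\setminus I_1$ outside every $\Phi(p)$ with $p\in[I_1]^2$. Next, choose $\beta\in I_1\setminus I_0$ outside every $\Phi(\{\alpha',\gamma\})$ with $\alpha'\in I_0$. Lastly, choose $\alpha\in I_0\setminus\Phi(\{\beta,\gamma\})$.
\end{proof}

\section{Extensibility of lifts}\label{sec2}

Throughout this section, $A_1$ and $A_2$ are unital $C^*$-algebras with the LP, and $A=A_1\ast A_2$. Given $\psi\in\UCP(A_1,B)$, we define
\[
\Ext(\psi,B)=\{\Psi\in\UCP(A,B):\Psi|_{A_1}=\psi\}.
\]
This set is convex and closed under pointwise norm limits. It is non-empty, as it contains the Markov product of $\psi$ with a state of $A_2$. Viewing $B$ inside its bidual, we define $\Ext(\psi,B^{**})$ in the same way.

\subsection{Approximation by Markov products}

Over the bidual, the part of a dilation that is generated by $\psi$ has an orthogonal complement. We will leave the action of $A_1$ on that part unchanged and approximate everything else.

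\begin{proposition}\label{prop:dense}
For every $\psi\in\UCP(A_1,B)$, the set $\Ext(\psi,B)$ is dense in $\Ext(\psi,B^{**})$ for the topology of pointwise weak-* convergence.
\end{proposition}

\begin{proof}
Realize $M=B^{**}$ as a von Neumann algebra on a Hilbert space $H$. Fix $\Theta\in\Ext(\psi,M)$, and let $K,V,\pi,\rho$ be given by Lemma~\ref{lem:stinespring}. The closed linear span $K_0$ of $\pi(A_1)VH$ contains $VH$ and reduces both $\pi(A_1)$ and $\rho(M')$.

We first put the complement of $K_0$ in a standard form. Choose an infinite set $T$ so large that $A$ has a unital representation on $\ell^2(T)$ and that $K\ominus K_0$ embeds in $H\otimes\ell^2(T)$ as a representation of $M'$. Add to $K$ the summand $H\otimes\ell^2(T)$, with $M'$ acting on the first factor and $A$ on the second. The conclusions of Lemma~\ref{lem:stinespring} still hold, and $K_0$ is unchanged. Now each of the $M'$-representations $K\ominus K_0$ and $H\otimes\ell^2(T)$ embeds in the other, so they are equivalent. We may thus assume that
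\[
K=K_0\oplus K_1,\qquad K_1=H\otimes\ell^2(T),\qquad\rho(y)|_{K_1}=y\otimes1.
\]
Write $\pi|_{A_1}=\pi_0\oplus\pi_1$ accordingly. For $t\in T$, let $W_t\colon H\to K$ be the isometry $h\mapsto h\otimes\delta_t$.

Let $\mathcal E\subseteq\Bdd(H,K)$ be the norm-closed linear span of the operators
\[
\pi(a)Vb\quad\text{and}\quad W_tb,\qquad a\in A_1,\ b\in B,\ t\in T.
\]
Then $V\in\mathcal E$ and $\mathcal EB\subseteq\mathcal E$, the set $\mathcal EH$ spans a dense subspace of $K$, and $\rho(y)\xi=\xi y$ for $\xi\in\mathcal E$ and $y\in M'$. For $a\in A_1$ we have $V^*\pi(a)V=\psi(a)\in B$ and $W_t^*\pi(a)V=0$, while $W_s^*W_t\in\{0,1\}$. Hence
\begin{equation}\label{eq:inner}
\xi^*\eta\in B\qquad\text{for all }\xi,\eta\in\mathcal E.
\end{equation}
It follows that the closed linear span $C_0$ of $\{\xi\eta^*:\xi,\eta\in\mathcal E\}$ is a $C^*$-algebra acting non-degenerately on $K$. Set $C=C_0+\C1$.

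We claim that $\rho(M')'\subseteq C''$. Let $x\in\rho(M')'$ and $\xi,\eta,\xi',\eta'\in\mathcal E$. The operator $\eta^*x\xi'$ commutes with $M'$, so it lies in $M$, which is the weak closure of $B$. Therefore $\xi(\eta^*x\xi')\eta'^*\in C''$, and so $C_0xC_0\subseteq C''$. An approximate unit of $C_0$ converges strongly to $1$, whence $x\in C''$.

By the claim, $\pi(A_2)\subseteq C''$. Moreover, $\pi_1(A_1)$ commutes with $M'\otimes1$, so it is contained in $C_1''$, where
\[
C_1=B\otimes\Cpt(\ell^2(T))+\C1\subseteq\Bdd(K_1).
\]
Lemma~\ref{lem:kaplansky} provides nets $w^\nu\in\UCP(A_1,C_1)$ and $u_2^\nu\in\UCP(A_2,C)$ converging pointwise strongly to $\pi_1$ and $\pi|_{A_2}$, respectively. We may index them by the same directed set. Put $u_1^\nu=\pi_0\oplus w^\nu$.

Both $u_1^\nu$ and $u_2^\nu$ take values in the unital $C^*$-algebra
\[
L=\{x\in\Bdd(K):x\mathcal E\subseteq\mathcal E\text{ and }x^*\mathcal E\subseteq\mathcal E\},
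\]
and $V^*LV\subseteq B$ by \eqref{eq:inner}. Thus
\[
\Psi_\nu(a)=V^*(u_1^\nu\ast u_2^\nu)(a)V
\]
defines an element of $\UCP(A,B)$. Since $VH\subseteq K_0$, we have $\Psi_\nu(a)=V^*\pi(a)V=\psi(a)$ for $a\in A_1$, so $\Psi_\nu\in\Ext(\psi,B)$. By Lemma~\ref{lem:continuity}, $\Psi_\nu(a)\to\Theta(a)$ strongly for every $a\in A$. These nets are bounded, so they also converge in the weak-* topology of $M$.
\end{proof}

\subsection{From approximate to exact extensions}

We now convert weak-* approximation into norm approximation. The convexity and iteration arguments below are classical in lifting theory \cite{arveson1977,effroshaagerup,pisier}. Proposition~\ref{prop:dense} allows us to carry them out without leaving $\Ext(\psi,B)$.

\begin{lemma}\label{lem:step}
Let $\varphi\in\UCP(A,B/J)$ and $\psi\in\UCP(A_1,B)$ satisfy $q\circ\psi=\varphi|_{A_1}$. Let $E,E'\subseteq A$ be finite and $\varepsilon,\varepsilon'>0$. Suppose that $\Psi\in\Ext(\psi,B)$ satisfies $\|q\Psi(a)-\varphi(a)\|<\varepsilon$ for all $a\in E$. Then there exists $\Psi'\in\Ext(\psi,B)$ such that
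\[
\|\Psi'(a)-\Psi(a)\|<\varepsilon\ \text{ for }a\in E\qquad\text{and}\qquad\|q\Psi'(a)-\varphi(a)\|<\varepsilon'\ \text{ for }a\in E'.
\]
\end{lemma}

\begin{proof}
Write $B^{**}=J^{**}\oplus(B/J)^{**}$, so that the second coordinate map is $q^{**}$, and let $p$ be the first coordinate map. Define
\[
\Theta(a)=\bigl(p\Psi(a),\varphi(a)\bigr)\qquad\text{for }a\in A.
\]
This map is u.c.p. On $A_1$ it equals $(p\psi,q\psi)=\psi$, so $\Theta\in\Ext(\psi,B^{**})$. Moreover, $q^{**}\Theta=\varphi$ and $\|\Theta(a)-\Psi(a)\|=\|\varphi(a)-q\Psi(a)\|$.

Give $Z=B^E\oplus(B/J)^{E'}$ the maximum norm. For $\Psi'\in\Ext(\psi,B^{**})$, set
\[
z(\Psi')=\left(\Bigl(\frac{\Psi'(a)-\Psi(a)}{\varepsilon}\Bigr)_{a\in E},\ \Bigl(\frac{q^{**}\Psi'(a)-\varphi(a)}{\varepsilon'}\Bigr)_{a\in E'}\right)\in Z^{**}.
\]
Then $\|z(\Theta)\|<1$. The set $\mathcal C=z(\Ext(\psi,B))$ is a convex subset of $Z$, and its weak-* closure in $Z^{**}$ contains $z(\Theta)$ by Proposition~\ref{prop:dense}.

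If $\mathcal C$ missed the open unit ball of $Z$, the Hahn--Banach theorem would give $f\in Z^*$ of norm one with $\operatorname{Re}f\geq1$ on $\mathcal C$. The same inequality would hold at $z(\Theta)$, which is impossible. Hence $\|z(\Psi')\|<1$ for some $\Psi'\in\Ext(\psi,B)$.
\end{proof}

\relativelifting*

\begin{proof}
Let $\psi$ be a u.c.p. lift of $\varphi|_{A_1}$. Fix a dense sequence $(a_n)_{n\geq1}$ in $A$, and set $E_0=\varnothing$ and $E_n=\{a_1,\dots,a_n\}$. Starting from any $\Psi_0\in\Ext(\psi,B)$, Lemma~\ref{lem:step} yields recursively $\Psi_n\in\Ext(\psi,B)$ such that
\[
\|q\Psi_n(a)-\varphi(a)\|<2^{-n}\quad\text{and}\quad\|\Psi_{n+1}(a)-\Psi_n(a)\|<2^{-n}\qquad\text{for }a\in E_n.
\]
The maps $\Psi_n$ are contractive, so they converge pointwise in norm on all of $A$. Their limit belongs to $\Ext(\psi,B)$ and lifts $\varphi$.
\end{proof}

\section{An obstruction above \texorpdfstring{$\aleph_1$}{aleph-1}}\label{sec3}

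In this section, $A$ is a unital $C^*$-algebra with the LP, and $S$ is its state space with the weak-* topology. The LP will give a continuous way of correcting arbitrary functionals to states. If $A$ is too large, we find a functional on which this correction must preserve three incompatible correlations.

\subsection{A retraction onto the state space}

Let $D$ be the set of self-adjoint contractions in $A$, and let $Q=[-4,4]^D$ with the product topology. By restriction to $D$, we regard every hermitian functional of norm at most $4$ as a point of $Q$. In particular, $S$ is a closed subspace of $Q$.

\begin{lemma}\label{lem:retraction}
There is a continuous map $r\colon Q\to S$ with $r|_S=\id_S$.
\end{lemma}

\begin{proof}
The restriction map $C(Q)\to C(S)$ is onto by Tietze's theorem. Hence the evaluation map $A\to C(S)$, which is u.c.p., has a lift $\psi\in\UCP(A,C(Q))$. Set $r(x)(a)=\psi(a)(x)$.
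\end{proof}

Fix such a map $r$, and set $\eta=1/100$. Given a finite set $F\subseteq D$ and $\delta\in\{1/n:n\geq1\}$, we say that $(F,\delta)$ \textbf{controls} a subset $E\subseteq A$ if, for all $x,y\in Q$,
\[
|x(b)-y(b)|<\delta\ \text{ for all }b\in F\quad\Longrightarrow\quad|r(x)(a)-r(y)(a)|<\eta\ \text{ for all }a\in E.
\]
Continuous functions on the compact space $Q$ are uniformly continuous, so every finite $E$ is controlled by some pair.

The next lemma produces many observables whose signs can be prescribed independently. It is modeled on the arguments used to find copies of $\ell^1(\kappa)$ in Banach spaces (compare \cite{talagrand}).

\begin{lemma}\label{lem:signs}
Suppose that $A$ has density character greater than $\aleph_1$. There exist a set $I$ of cardinality $\aleph_2$, elements $a_\alpha\in D$ for $\alpha\in I$, and a continuous map $f\colon\{\pm1\}^I\to S$ such that
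\[
s_\alpha\,f(s)(a_\alpha)>1-2\eta\qquad\text{for all }s\in\{\pm1\}^I\text{ and }\alpha\in I.
\]
\end{lemma}

\begin{proof}
By recursion on $\alpha<\omega_2$, we choose states $\mu_\alpha^{\pm}$, an element $a_\alpha\in D$, and a pair $(F_\alpha,\delta_\alpha)$ controlling $\{a_\alpha\}$.

At stage $\alpha$, let $X_\alpha$ be the closed real linear span of $\{1\}\cup\bigcup_{\beta<\alpha}F_\beta$. It has density character at most $\aleph_1$, so it is a proper subspace of the self-adjoint part of $A$. Take a hermitian functional of norm $2$ that vanishes on $X_\alpha$, and let $\mu_\alpha^+-\mu_\alpha^-$ be its Jordan decomposition. Since $\mu_\alpha^+(1)=\mu_\alpha^-(1)$ and these two numbers add up to $2$, both $\mu_\alpha^+$ and $\mu_\alpha^-$ are states. Choose $a_\alpha\in D$ with $(\mu_\alpha^+-\mu_\alpha^-)(a_\alpha)>2-\eta$. Then
\begin{equation}\label{eq:signs}
\mu_\alpha^+(a_\alpha)>1-\eta\qquad\text{and}\qquad-\mu_\alpha^-(a_\alpha)>1-\eta.
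\end{equation}
Finally, choose $(F_\alpha,\delta_\alpha)$ controlling $\{a_\alpha\}$.

By the $\Delta$-system lemma, there are $I\subseteq\omega_2$ of cardinality $\aleph_2$ and a finite set $R$ with $F_\alpha\cap F_\beta=R$ for distinct $\alpha,\beta\in I$. After removing the least element of $I$, we have $R\subseteq X_\alpha$ for all $\alpha\in I$, so $\mu_\alpha^+$ and $\mu_\alpha^-$ agree on $R$. Shrinking $I$ without changing its cardinality, we may assume that $\delta_\alpha=\delta$ is constant. As $[-1,1]^R$ is compact, we may further assume that there is $z\in[-1,1]^R$ with
\[
|\mu_\alpha^\pm(b)-z(b)|<\delta\qquad\text{for all }\alpha\in I\text{ and }b\in R.
\]

For $s\in\{\pm1\}^I$, define $x_s\in Q$ by
\[
x_s(b)=
\begin{cases}
z(b)&\text{if }b\in R,\\
\mu_\alpha^{s_\alpha}(b)&\text{if }b\in F_\alpha\setminus R\text{ for some }\alpha\in I,\\
0&\text{otherwise}.
\end{cases}
\]
Each coordinate of $x_s$ depends on at most one coordinate of $s$, so $f(s)=r(x_s)$ is continuous. On $F_\alpha$, the point $x_s$ differs by less than $\delta$ from the state $\mu_\alpha^{s_\alpha}$, which is fixed by $r$. Hence $|f(s)(a_\alpha)-\mu_\alpha^{s_\alpha}(a_\alpha)|<\eta$, and we conclude by \eqref{eq:signs}.
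\end{proof}

\subsection{Incompatibility around a triangle}

Any two of the observables $a_\alpha$ can be made almost opposite in a suitable state, but three of them cannot be pairwise opposite in the same state.

\densitybound*

\begin{proof}
Suppose otherwise, and take $I$, $(a_\alpha)$ and $f$ as in Lemma~\ref{lem:signs}. For a state $\mu$, write $\|a\|_\mu=\mu(a^*a)^{1/2}$. Integrating against the Haar probability measure of $\{\pm1\}^I$, define
\[
\omega(a)=\int f(s)(a)\,ds\qquad\text{and}\qquad\lambda_p(a)=\int s_\alpha s_\beta\,f(s)(a)\,ds\quad\text{for }p=\{\alpha,\beta\}\in[I]^2.
\]
Then $\omega$ is a state, and each $\lambda_p$ is a hermitian functional of norm at most one. The functions $s\mapsto s_\alpha s_\beta$ are orthonormal, so Bessel's inequality gives
\begin{equation}\label{eq:bessel}
\sum_{p\in[I]^2}|\lambda_p(b)|^2\leq1\qquad\text{for every }b\in D.
\end{equation}

For $p=\{\alpha,\beta\}$, the functional $\mu_p=\omega-\lambda_p$ is the average of $f(s)$ over the set $\{s:s_\alpha=-s_\beta\}$, so it is a state. By Lemma~\ref{lem:signs}, for every $s$ we have
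\[
\|a_\alpha-s_\alpha1\|_{f(s)}^2\leq2-2s_\alpha f(s)(a_\alpha)\leq4\eta\qquad\text{and}\qquad f(s)(a_\alpha^2)\geq(1-2\eta)^2\geq1-4\eta,
\]
and likewise for $\beta$. If $s_\alpha=-s_\beta$, the first estimate gives $\|a_\alpha+a_\beta\|_{f(s)}\leq4\sqrt\eta$. Averaging, we obtain
\begin{equation}\label{eq:pair}
\mu_p\bigl((a_\alpha+a_\beta)^2\bigr)\leq16\eta,\qquad\mu_p(a_\alpha^2)\geq1-4\eta,\qquad\mu_p(a_\beta^2)\geq1-4\eta.
\end{equation}

Choose $(F_p,\delta_p)$ controlling $E_p=\{(a_\alpha+a_\beta)^2,a_\alpha^2,a_\beta^2\}$. Let $\Phi(p)$ be the union of all $p'\in[I]^2$ such that $|\lambda_{p'}(b)|\geq\delta_p/2$ for some $b\in F_p$. This set is finite by \eqref{eq:bessel}. Let $\alpha,\beta,\gamma$ be given by Lemma~\ref{lem:kuratowski}, and consider
\[
x=\omega-\lambda_{\{\alpha,\beta\}}-\lambda_{\{\beta,\gamma\}}-\lambda_{\{\alpha,\gamma\}}\in Q\qquad\text{and}\qquad\mu=r(x)\in S.
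\]

Let $p$ be one of the three pairs in $\{\alpha,\beta,\gamma\}$. Each of the other two pairs $p'$ contains the third index, which is not in $\Phi(p)$. Hence $|\lambda_{p'}(b)|<\delta_p/2$ for $b\in F_p$, and so $|x(b)-\mu_p(b)|<\delta_p$ for $b\in F_p$. Since $r(\mu_p)=\mu_p$, the states $\mu$ and $\mu_p$ differ by less than $\eta$ on $E_p$. By \eqref{eq:pair}, we have $\|a_\alpha\|_\mu^2\geq1-5\eta$, while each of
\[
\|a_\alpha+a_\beta\|_\mu,\qquad\|a_\beta+a_\gamma\|_\mu,\qquad\|a_\alpha+a_\gamma\|_\mu
\]
is at most $\sqrt{17\eta}$. The identity
\[
2a_\alpha=(a_\alpha+a_\beta)-(a_\beta+a_\gamma)+(a_\alpha+a_\gamma)
\]
now gives $4(1-5\eta)\leq9\cdot17\eta$. This is false for $\eta=1/100$.
\end{proof}

\begin{remark}
The LP was used only in Lemma~\ref{lem:retraction}. Thus, the state space of a unital $C^*$-algebra of density character greater than $\aleph_1$ is never an absolute retract, and lifting already fails for commutative $B$. Since the LP of a non-unital algebra is defined through its unitization, Theorem~\ref{thm:B} also holds without a unit.
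\end{remark}

\section{Applications and permanence properties}\label{sec4}

\subsection{The free case}

\freeproducts*

\begin{proof}
Assume (ii), and identify $I$ with an ordinal $\kappa\leq\omega_1$. For $\alpha\leq\kappa$, let $P_\alpha=\ast_{\beta<\alpha}A_\beta$, with $P_0=\C$. We prove by transfinite induction that $P_\alpha$ has the LP.

Suppose that this holds for all $\beta<\alpha$, and let $\varphi\in\UCP(P_\alpha,B/J)$. We construct u.c.p. lifts $\psi_\beta$ of $\varphi|_{P_\beta}$ for $\beta\leq\alpha$, each extending the previous ones. There is only one choice for $\psi_0$. If $\beta<\alpha$, then $\beta$ is countable, so $P_\beta$ is separable, and it has the LP by the induction hypothesis. Proposition~\ref{prop:A} therefore extends $\psi_\beta$ to a lift $\psi_{\beta+1}$ on $P_{\beta+1}=P_\beta\ast A_\beta$. If $\beta\leq\alpha$ is a limit ordinal, then $\bigcup_{\beta'<\beta}P_{\beta'}$ is dense in $P_\beta$, and the union of the earlier lifts extends by continuity to a u.c.p. lift $\psi_\beta$. The map $\psi_\alpha$ lifts $\varphi$, which completes the induction and proves (i).

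Conversely, assume (i). For $I'\subseteq I$, write $P_{I'}=\ast_{i\in I'}A_i$. The Markov product of $\id_{P_{I'}}$ with a state of $P_{I\setminus I'}$ is a u.c.p. map $P_I\to P_{I'}$ that fixes $P_{I'}$ and sends the remaining factors to scalars. In particular, each $A_i$ is a retract of $P_I$, and so has the LP. As the factors have dimension at least two, we also get $P_{I'}\neq P_I$ whenever $I'\neq I$. By Theorem~\ref{thm:B}, $P_I$ has a dense subset of cardinality at most $\aleph_1$. Each of its elements lies in the free product of countably many factors, so $P_I=P_{I'}$ for some $I'$ with $|I'|\leq\aleph_1$. Hence $|I|\leq\aleph_1$.

For the last statement, $C^*(\F_\kappa)$ is the free product of $\kappa$ copies of $C(\T)$, which has the LP because it is separable and nuclear \cite{choieffros}.
\end{proof}

\begin{corollary}
There is a group of cardinality $\aleph_1$ with the LP, and no larger group has the LP. The free group of rank $2^{\aleph_0}$ has the LP if and only if the continuum hypothesis holds.
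\end{corollary}

\begin{proof}
Distinct elements of a group $\Gamma$ are at distance at least $\sqrt2$ in $C^*(\Gamma)$, so this algebra has density character at least $|\Gamma|$. Now apply Theorems~\ref{thm:B} and~\ref{thm:C}.
\end{proof}

\subsection{Twists and measure equivalence}

Given a normalized $2$-cocycle $\sigma\colon\Gamma\times\Gamma\to\T$, the algebra $C^*(\Gamma,\sigma)$ is the universal $C^*$-algebra generated by unitaries $u_g$ with $u_gu_h=\sigma(g,h)u_{gh}$. By the usual dilation argument, a unital linear map $\psi$ from the span of the $u_g$ into $B$ extends to a u.c.p. map if and only if $[\psi(u_g^*u_h)]_{g,h\in F}\geq0$ for every finite $F\subseteq\Gamma$.

\begin{definition}
A countable group $\Lambda$ is a \textbf{measure subgroup} of a countable group $\Gamma$ if the two groups have commuting, free, measure-preserving Borel actions on a non-zero standard $\sigma$-finite measure space, both actions have Borel fundamental domains, and that of $\Gamma$ has finite measure. If this can be arranged with both domains of finite measure, the groups are \textbf{measure equivalent}.
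\end{definition}

For both parts of Theorem~\ref{thm:D}, we move the lifting problem into an algebra graded by $\Gamma$, solve it there, and keep only the $g$-th Fourier coefficient of the value at $g$. Extracting a positive definite function in this way is a device of Haagerup \cite{haagerup}. The integration over a fundamental domain follows the treatment of the Haagerup property under measure equivalence (see \cite{jolissaint}).

\permanence*

\begin{proof}[Proof of (1)]
Let $\varphi\in\UCP(C^*(\Gamma,\sigma),B/J)$. Let $C=C^*(\Gamma,\bar\sigma)$, with generating unitaries $v_g$ and canonical tracial state $\tau$. We use minimal tensor products. Since $g\mapsto u_g\otimes v_g$ is a unitary representation of $\Gamma$, the function
\[
g\longmapsto\varphi(u_g)\otimes v_g\in(B/J)\otimes C
\]
is positive definite. The $*$-homomorphism $q\otimes\id\colon B\otimes C\to(B/J)\otimes C$ is onto, so the LP of $\Gamma$ gives a positive definite lift $\Psi\colon\Gamma\to B\otimes C$ with $\Psi(e)=1$. Define a unital linear map by
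\[
\psi(u_g)=(\id\otimes\tau)\bigl(\Psi(g)(1\otimes v_g^*)\bigr).
\]
Then $q\psi(u_g)=\varphi(u_g)$.

Given $g,h\in\Gamma$, write $u_g^*u_h=c\,u_{g^{-1}h}$ with $c\in\T$. Then $v_g^*v_h=\bar c\,v_{g^{-1}h}$, so $c\,v_{g^{-1}h}^*=v_h^*v_g$. As $\tau$ is a trace,
\[
\psi(u_g^*u_h)=(\id\otimes\tau)\bigl((1\otimes v_g)\Psi(g^{-1}h)(1\otimes v_h)^*\bigr).
\]
These entries form positive matrices, because $\Psi$ is positive definite and $\id\otimes\tau$ is completely positive. Hence $\psi$ extends to a u.c.p. lift of $\varphi$.
\end{proof}

\begin{proof}[Proof of (2)]
Let $(\Omega,m)$ witness that $\Lambda$ is a measure subgroup of $\Gamma$. Let $X$ and $Y$ be fundamental domains for $\Gamma$ and $\Lambda$, respectively, and normalize $m$ so that $m(X)=1$. Define $\ell\colon\Omega\to\Lambda$ by $x\in\ell(x)Y$, so that $\ell(\lambda x)=\lambda\ell(x)$.

Choose a countable free group $\F$ with a surjection onto $\Lambda$, and a set-theoretic section $w\colon\Lambda\to\F$. Put $B=C^*(\F)$, and let $q\colon B\to C^*(\Lambda)$ be the induced map. Since $B$ has the LP, it suffices to show that $C^*(\Lambda)$ is a retract of $B$. We will find a positive definite $\psi\colon\Lambda\to B$ with $\psi(e)=1$ and $q\psi(\lambda)=\lambda$.

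Let $\mathcal B$ be the $C^*$-algebra of bounded $\Lambda$-invariant Borel functions $\Omega\to B$ with the supremum norm, and let $\mathcal B_0=\{q\circ f:f\in\mathcal B\}$, which is a quotient of $\mathcal B$. The group $\Gamma$ acts on both algebras by $(g\cdot f)(x)=f(g^{-1}x)$. We obtain a surjection of full crossed products $\mathcal B\rtimes\Gamma\to\mathcal B_0\rtimes\Gamma$. It intertwines the canonical conditional expectations onto $\mathcal B$ and $\mathcal B_0$, both of which we denote by $\mathbb E$. We write $U_g$ for the implementing unitaries.

The functions $c_g(x)=\ell(x)^{-1}\ell(g^{-1}x)$ are $\Lambda$-invariant. They belong to $\mathcal B_0$, as $c_g=q\circ w\circ c_g$, and satisfy $c_{gh}=c_g\,(g\cdot c_h)$. Thus $g\mapsto c_gU_g$ is a unitary representation of $\Gamma$ in $\mathcal B_0\rtimes\Gamma$. By the LP of $\Gamma$, it has a positive definite lift $\Psi\colon\Gamma\to\mathcal B\rtimes\Gamma$ with $\Psi(e)=1$. Define a kernel on pairs of points in the same $\Gamma$-orbit by
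\[
k(x,g^{-1}x)=\mathbb E\bigl(\Psi(g)U_g^*\bigr)(x)\in B.
\]
It satisfies
\begin{equation}\label{eq:kernel}
k(x,x)=1,\qquad k(\lambda x,\lambda y)=k(x,y),\qquad q(k(x,y))=\ell(x)^{-1}\ell(y).
\end{equation}
By equivariance of $\mathbb E$,
\[
k(g^{-1}x,h^{-1}x)=\mathbb E\bigl(U_g\Psi(g^{-1}h)U_h^*\bigr)(x),
\]
so $k$ is a positive definite kernel on every $\Gamma$-orbit.

For $\lambda\in\Lambda$, the set $\lambda X$ is again a fundamental domain for $\Gamma$. Let $p_\lambda(x)$ be the unique point of $\Gamma x\cap\lambda X$, and set
\[
t_\lambda(x)=w\bigl(\lambda^{-1}\ell(p_\lambda(x))\bigr),\qquad L_x(\lambda,\lambda')=t_\lambda(x)\,k\bigl(p_\lambda(x),p_{\lambda'}(x)\bigr)\,t_{\lambda'}(x)^*.
\]
Each $L_x$ is a positive definite $B$-valued kernel on $\Lambda$. By \eqref{eq:kernel}, we have $L_x(\lambda,\lambda)=1$ and $q(L_x(\lambda,\lambda'))=\lambda^{-1}\lambda'$. Moreover, $L_x$ depends only on the $\Gamma$-orbit of $x$. For $\theta\in\Lambda$ we have $p_{\theta\lambda}(\theta x)=\theta p_\lambda(x)$, and therefore
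\[
L_{\theta x}(\theta\lambda,\theta\lambda')=L_x(\lambda,\lambda').
\]
A bounded $\Gamma$-invariant Borel function has the same integral over the fundamental domains $X$ and $\theta X$. It follows that the Bochner integral $\int_XL_x(\lambda,\lambda')\,dm(x)$ depends only on $\lambda^{-1}\lambda'$. Denoting it by $\psi(\lambda^{-1}\lambda')$, we obtain the required function $\psi$.
\end{proof}

\begin{corollary}
The following hold:
\begin{enumerate}
\item If one lattice in a locally compact second countable group $G$ has the LP, then every discrete subgroup of $G$ has the LP.
\item No group that is measure equivalent to $\F_2\times\F_2$ has the LP. This applies to $\SL_2(\Z[1/p])$ for every prime $p$, to $\SL_2(\Z[\sqrt2])$, and to the simple groups constructed in \cite{burgermozes}.
\end{enumerate}
\end{corollary}

\begin{proof}
A group containing a lattice is unimodular. The left and right translation actions on $G$ with Haar measure then show that every discrete subgroup is a measure subgroup of the lattice. This proves (1).

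The group $\F_2\times\F_2$ fails the LLP \cite{ioana,roydor}, and hence the LP, so the first claim of (2) follows from Theorem~\ref{thm:D}. The listed groups are lattices in $\SL_2(\R)\times\SL_2(\Q_p)$, in $\SL_2(\R)\times\SL_2(\R)$, and in the product of the automorphism groups of two regular trees of degree at least three, respectively. Each of these ambient groups also contains, as a lattice, a product of two non-abelian free groups of finite rank. Such a product is isomorphic to a finite-index subgroup of $\F_2\times\F_2$.
\end{proof}

\end{document}
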